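\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OK}{\mathcal O_K}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Res}{Res}
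\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\length}{length}

\title[Conductor-discriminant inequality]{Conductor-discriminant inequality for arbitrary curves in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Artin conductor of a curve over a discretely valued field with perfect residue field in terms of an equation $f(x,y)=0$. If $f$ defines a smooth curve of positive genus on a toric surface, the negative of the Artin conductor is at most the valuation of the discriminant of $f$, for every Newton polygon and every residue characteristic. We compute the difference, and show that it vanishes exactly when the model defined by $f$ has at worst rational double points. Every curve of genus at least $2$ has an equation with at worst nodes, and we extend the inequality to such equations, with a correction term for nodes that degenerate on reduction. The applications include wildly ramified superelliptic curves, and a sharper form of the inequality of Obus and Srinivasan for hyperelliptic curves.
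\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to free the conductor-discriminant inequality from its assumptions on the residue characteristic and on the shape of the equation.

\subsection{Main theorem}\label{Smain}
Fix a field $K$ with normalized discrete valuation $\nu$, valuation ring $\OK$, and perfect residue field $k$ of any characteristic. Consider a smooth projective geometrically connected curve $X/K$ of genus $g\geq1$, with minimal proper regular model $\mc X$. Its \emph{Artin conductor} is
\[
\Art(X/K)=\Art(\mc X/\OK)=\chi(X_{\ol K})-\chi(\mc X_{\ol k})-\Sw H^1(X_{\ol K},\Q_\ell),
\]
and the same formula defines $\Art$ for the other regular models of $X$. By \cite[Proposition~1]{Liu94}, the number $-\Art(X/K)$ is the conductor exponent of the Jacobian, plus the number of components of $\mc X_{\ol k}$, minus one. Obus and Srinivasan \cite{OS} proved that it is at most the valuation of the discriminant of any integral Weierstrass equation, when $X$ is hyperelliptic and $\operatorname{char}k\neq2$.

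We work with general equations in two variables. Let $P\subset\mathbb R^2$ be a convex lattice polygon having an interior lattice point, and let $Q$ be the convex hull of its interior lattice points. Let $T/\Z$ be the minimal toric resolution of the toric surface of $P$. A Laurent polynomial $f\in\OK[x^{\pm1},y^{\pm1}]$ with exponents in $P$ and nonzero reduction defines a flat divisor $\mc W_f\subset T_{\OK}$, whose generic fiber we call $C_f$. The scheme $\mc W_f$ need not be normal.

The \emph{discriminant} $\disc_P$ is the primitive integer polynomial in the coefficients of $f$ that cuts out the divisor of singular curves, with its natural multiplicities (see \S\ref{Sdisc}). It is the $A$-discriminant of \cite{GKZ} for $A=P\cap\Z^2$, times a monomial in the coefficients at the singular vertices of $P$. For Weierstrass equations and for plane curves it is the usual discriminant.

\begin{defn}\label{Deq}
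We call $f$ a \emph{smooth equation} for $X$ if $C_f\cong X$. We call $f$ a \emph{nodal equation} for $X$ if $g\geq2$, $\dim Q=2$, and $C_f$ is a geometrically integral nodal curve with normalization $X$. In both cases, let $z_1,\dots,z_r$ be the geometric nodes of $C_f$.
\begin{enumerate}
\item Let $G$ be the Laurent polynomial with exponents in $P$ and indeterminate coefficients. The coefficient of $t^r$ in $\disc_P(f+tG)$ is a form in these indeterminates. Let $\Delta(f)$ be the least valuation of a coefficient of this form.
\item Choose a toric chart $\mathbb A^2\subset T$ containing the reduction of $z_i$, and let $a_ix_i^2+b_ix_iy_i+c_iy_i^2$ be the quadratic term in the Taylor expansion at $z_i$ of the equation of $\mc W_f$ on that chart. Put $h(f)=\sum_i\nu(b_i^2-4a_ic_i)$.
\end{enumerate}
\end{defn}

Thus $h(f)=0$ exactly when every node reduces to a node. For a smooth equation, $h(f)=0$ and $\Delta(f)=\nu(\disc_P(f))$. \emph{Every} curve of genus at least $2$ has a smooth or nodal equation: since $K$ is infinite, one can take a general projection to $\PP^2$ \cite[IV, \S3]{Har}.

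\begin{theorem}\label{Tmain}
If $f$ is a smooth equation for $X$, then
\begin{equation}\label{Esmooth}
-\Art(X/K)\leq\nu(\disc_P(f)).
\end{equation}
More generally, if $f$ is a smooth or nodal equation for $X$, then
\begin{equation}\label{Enodal}
-\Art(X/K)\leq\Delta(f)+\tfrac32h(f).
\end{equation}
\end{theorem}

In \cite[\S1.2.1]{OS} the authors ask for an interpretation of the difference between the two sides of their inequality. We give one for every smooth equation $f$. The module $H^0(\mc W_f,\omega)$ has as a basis the residues of the forms $x^iy^jf^{-1}\frac{dx}x\wedge\frac{dy}y$ with $(i,j)\in Q\cap\Z^2$. It contains $H^0(\mc X,\omega)$, and we write $\ell(f)$ for the length of the quotient. Let $\tau$ be the length of the torsion of $H^1(\mc X,\omega)$. On a regular model dominating both $\mc X$ and $\mc W_f$, the pullbacks of the dualizing sheaves satisfy $\omega_{\mc X}=\omega_{\mc W_f}(-Z)$ for a vertical divisor $Z$. Put
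\[
e=\ell(f)+\tau,\qquad\kappa=Z\cdot(\omega_{\mc W_f}+\omega_{\mc X}).
\]

\begin{theorem}\label{Tdiff}
If $f$ is a smooth equation for $X$, then
\[
\nu(\disc_P(f))+\Art(X/K)=12e-\kappa,\qquad0\leq\kappa\leq11e.
\]
Equality holds in \eqref{Esmooth} if and only if $\mc W_f$ is normal with at worst rational double points.
\end{theorem}

For hyperelliptic curves we obtain a better bound on $\kappa$. It strengthens the theorem of \cite{OS} even in odd residue characteristic.

\begin{corollary}\label{Chyp}
Let $f=y^2+a(x)y-b(x)$ be an integral Weierstrass equation for $X$, with $\deg a\leq g+1$ and $\deg b\leq2g+2$, and let $\disc(f)$ be its discriminant. In every residue characteristic,
\[
-\Art(X/K)\leq\nu(\disc(f))-\frac{8g+4}{g}\,\ell(f).
\]
\end{corollary}

The right hand side does not depend on the equation. It is $1/g$ times the order, with respect to $H^0(\mc X,\omega)$, of the canonical element $\disc(f)^g\bigl(\bigwedge_{i=0}^{g-1}x^i\,dx/f_y\bigr)^{\otimes(8g+4)}$ studied in \cite{Kau,Mau}. For $g=2$ it is Liu's $\Delta_{\min}$.

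\begin{corollary}\label{Csuper}
Let $X$ be given by $y^n=F(x,1)$, where $n\neq0$ in $K$ and $F$ is a separable binary form over $\OK$ whose degree $d$ is divisible by $n$. Then
\[
-\Art(X/K)\leq(n-1)\,\nu(\disc(F))+n(d-2)\,\nu(n).
\]
\end{corollary}

The last term is optimal, by Example~\ref{Ewild}. We do not claim the same for the correction term in \eqref{Enodal}, and we leave the following open.

\begin{question}
Does $-\Art(X/K)\leq\Delta(f)$ hold for every nodal equation?
\end{question}

\subsection{Related work of other authors}
\subsubsection{Cyclic covers of the line}
For elliptic curves, conductor and minimal discriminant are related by the formula of Ogg and Saito \cite{Sai}. Liu \cite{Liu94} settled genus $2$ in all residue characteristics. In higher genus and odd residue characteristic, the inequality was proved by Srinivasan \cite{Sri15,Sri19} under hypotheses on the Weierstrass points, and in general in \cite{OS}. The sharper bound of Corollary~\ref{Chyp} was known in genus $2$ \cite{Liu94}, in residue characteristic $0$ \cite{Mat}, and for semistable curves \cite{CH,Kau,Mau}.

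Obus, Srinivasan and Stewart \cite{OSS,Ste} recently treated all cyclic covers of $\PP^1$ of degree prime to $\operatorname{char}k$. The case $\nu(n)=0$ of Corollary~\ref{Csuper} is due to them. Their theorem also allows $F$ to have repeated roots, and we do not recover that part of it.

\subsubsection{Other curves}
Sutherland asked whether the conductor exponent of a smooth plane curve is bounded by the valuation of its discriminant. The question is recorded in \cite[\S5.2]{BKSW}, where it is answered for Picard curves in residue characteristic other than $2$ and $3$. Inequality \eqref{Esmooth} for the standard triangles gives a positive answer. Eriksson \cite{Eri} related discriminants coming from projective duality to Deligne's discriminant and to Artin conductors, and Proposition~\ref{Puniv} is a toric version of his comparison for plane curves. Dokchitser \cite{Dok} constructs regular models from Newton polygons under a nondegeneracy condition on the reduction. We impose no such condition.

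Over $\CC$, the expression $12e-\kappa$ occurs in Laufer's formula for the Milnor number of a surface singularity \cite{Lau}. Bounds for $\kappa$ in terms of $e$ appear in Enokizono's work \cite{Eno} on complex plane curve fibrations and hypersurface singularities. We do not use these results.

\subsection{Summary of proof strategy}
The proofs in \cite{OS,OSS} resolve singularities and count components. We instead start from Saito's theorem, which identifies $-\Art(X/K)$ with the order of vanishing of Mumford's isomorphism, as \cite{Sai,Liu94} do in genus $1$ and $2$. In \S\ref{Sdeligne} this gives
\[
\Delta(f)+\Art(X/K)=13e_1-e_2,
\]
where $e_1$ and $e_2$ compare the lattices of differentials and of quadratic differentials on $\mc W_f$ with those on $\mc X$.

It remains to produce enough quadratic differentials on $\mc X$, and in \S\ref{Sproof} we do so by multiplying differentials. Passing to leading monomials turns this into a problem on sumsets. We show that if $U$ omits $c$ lattice points of $Q$, then $U+U$ omits at most $6c$ lattice points of $2Q$. This is false for general polygons, and the proof uses the fact that $Q$ comes from the interior of $P$. For a smooth equation it gives $e_2\leq12e_1$, which suffices because $12<13$. When $Q$ is a segment, we use a local form of the stability argument of Cornalba and Harris \cite{CH} instead.

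\begin{example}\label{Ewild}
Let $K$ be the completed maximal unramified extension of $\Q_p$. Suppose that $p\mid n\mid d$ and $d\geq3$, and take
\[
f=y^n-x^{d-1}-1-p.
\]
The corresponding form $F$ of degree $d$ has unit discriminant. The model $\mc W_f$ is smooth except at the ideals $\mf m=(p,x,y-\zeta)$, where $\zeta$ is an $n$th root of unity of order prime to $p$. At these points $f\equiv-p\pmod{\mf m^2}$, so $\mc W_f$ is regular. By Theorem~\ref{Tdiff} and \eqref{Esuper} below, $-\Art(X/K)=n(d-2)\nu(n)$.
\end{example}

\section*{Notation and conventions}
Our statements are unaffected by strict henselization and completion. We therefore assume that $K$ is complete and $k$ is algebraically closed. We fix a uniformizer $\pi$ and extend $\nu$ to $\ol K$. If $\Lambda$ is a lattice in a vector space over a finite extension of $K$ and $\alpha$ is an automorphism of that space, we put $[\Lambda:\alpha\Lambda]=\nu(\det\alpha)$.

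The letter $\omega$ denotes a relative dualizing sheaf. For a proper flat Gorenstein family of curves $\mc C$, we write $\lambda_n(\mc C)=\det R\Gamma(\mc C,\omega^n)$. This is a line bundle on the base, and it commutes with base change. In intersection products, line bundles are written additively. Since $\mc X$ is minimal and $g\geq1$, the sheaf $\omega_{\mc X}$ is nef, that is, it has nonnegative degree on all vertical curves \cite[\S9.3]{Liu02}.

For a lattice polygon $Q$, we write $|Q|$ for the number of its lattice points and $\per(Q)$ for its lattice perimeter. The perimeter of a segment is twice its lattice length, and that of a point is $0$.

\section{Deligne's discriminant and regular models}\label{Sdeligne}

\subsection{The discriminant of a polygon}\label{Sdisc}
Laurent polynomials with exponents in $P$ are the sections of a globally generated line bundle $D$ on $T$. Put $L=\omega_T\otimes D$, so that $\omega_{\mc W_f}=L|_{\mc W_f}$. We use the following facts from toric geometry, valid over any field \cite{Ful,Mus}. A nef line bundle $N$ is globally generated, its polygon has lattice vertices, and it has no higher cohomology. If its polygon is two-dimensional, then $\omega_T\otimes N$ has no higher cohomology either.

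\begin{lemma}\label{Ltoric}
The bundle $L$ is nef with polygon $Q$. For $\mc W=\mc W_f$ we have $H^0(\mc W,\omega)=H^0(T_{\OK},L)$ and $H^1(\mc W,\omega)=\OK$. If $\dim Q=2$, then $H^0(T_{\OK},L^2)\to H^0(\mc W,\omega^2)$ is surjective and $H^1(\mc W,\omega^2)=0$.
\end{lemma}

\begin{proof}
The interior lattice points of $P$ give a basis of $H^0(L)$, so $L$ is effective. Let $E$ be a boundary curve of $T$. If $E^2\geq0$, then $E$ is nef and $L\cdot E\geq0$. Otherwise we use $L\cdot E=D\cdot E-2-E^2$, which is nonnegative if $E^2\leq-2$. If $E^2=-1$, then $E$ is not an exceptional curve of the minimal resolution, so $D\cdot E\geq1$ and again $L\cdot E\geq0$. Thus $L$ is nef, and its polygon is $Q$. The other assertions follow from the exact sequences
\[
0\to\omega_T\otimes L^{n-1}\to L^n\to\omega_{\mc W}^n\to0\qquad(n=1,2).\qedhere
\]
\end{proof}

Let $B$ be the affine space over $\Z$ of sections of $D$, with the zero section removed. Let $\mc C\subset T\times B$ be the universal curve, and let $\Sigma\subset\mc C$ be its singular scheme over $B$. Locally, $\Sigma$ is cut out by the equation of $\mc C$ and its two partial derivatives.

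The sections of $D$ embed the complement $T^\circ$ of the exceptional curves. Hence the part of $\Sigma$ over $T^\circ$ has codimension $3$ in $T^\circ\times B$, in every characteristic. A member of $\mc C$ meets an exceptional curve $E$ only if the coefficient at the corresponding vertex of $P$ vanishes. If it is singular all along $E$, then a second coefficient vanishes too. Indeed, as $L$ is globally generated, some interior point of $P$ gives a section of $D$ with a simple zero along $E$. Two things follow. The general member of $\mc C$ is smooth in every characteristic, and $\Sigma$ is finite over an open set $B'\subset B$ whose complement has codimension at least $2$. We take $B'$ maximal.

Over $B'$ the scheme $\Sigma$ is a local complete intersection. The direct image of $\mc O_\Sigma$ is therefore Cohen--Macaulay of codimension $1$, so it is locally the cokernel of an injective square matrix. The determinants of these matrices define a divisor. We let $\disc_P$ be its equation, a primitive integer polynomial that is unique up to sign. The part of $\Sigma$ over $T^\circ$ contributes the $A$-discriminant, by biduality, and the rest contributes powers of vertex coefficients. Specializing the matrices gives
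\begin{equation}\label{Elength}
\nu(\disc_P(f))=\length\mc O_{\Sigma_f}
\end{equation}
whenever the singular scheme $\Sigma_f$ of $\mc W_f\to\operatorname{Spec}\OK$ has finite length.

For any smooth proper family $\mc Z$ of geometrically connected curves, Mumford and Deligne constructed a generator $\mu_{\mc Z}$ of $\lambda_1^{13}\otimes\lambda_2^{-1}$, canonical up to sign and compatible with base change. See \cite[Theorem~5.10]{Mum} and \cite{Sai}.

\begin{theorem}[{Saito \cite[Theorem~1]{Sai}}]\label{Tsaito}
Let $\mc Z$ be a proper flat regular model of a smooth geometrically connected curve, over a discrete valuation ring with algebraically closed residue field. The order of $\mu$ with respect to the lattice $\lambda_1(\mc Z)^{13}\otimes\lambda_2(\mc Z)^{-1}$ is $-\Art(\mc Z)$.
\end{theorem}

\begin{prop}\label{Puniv}
There is a generator $\beta$ of $\lambda_1(\mc C)^{13}\otimes\lambda_2(\mc C)^{-1}$ on all of $B$ such that $\mu_{\mc C}=\disc_P\cdot\,\beta$ wherever $\mc C$ is smooth over $B$.
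\end{prop}

\begin{proof}
We must show that $\mu_{\mc C}$ and $\disc_P$ have the same divisor on the regular scheme $B$. Neither divisor contains a fiber of $B\to\operatorname{Spec}\Z$, because smooth members exist in every characteristic. So it suffices to compare their orders at the points of a general line in $B_\CC$. Such a line lies in $B'$, and the total space over it is smooth by Bertini's theorem, as $D$ is globally generated. By Theorem~\ref{Tsaito}, the order of $\mu_{\mc C}$ at a point of the line is the jump in the Euler characteristic of the fiber. This jump is the sum of the Milnor numbers of the fiber, which is the length of the singular scheme. By \eqref{Elength}, it is the order of $\disc_P$.
\end{proof}

\subsection{A formula for the Artin conductor}\label{Sformula}
From now on $f$ is a smooth or nodal equation for $X$, and we write $\mc W=\mc W_f$ and $C=C_f$. Choose a finite extension $K'/K$ over which the nodes and their branches are defined, and let $R$ be its valuation ring. If there are no nodes, take $K'=K$. We extend models and lattices to $R$ by base change, without normalizing, and keep their names.

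Let $x_i,y_i$ be the coordinates centered at $z_i$ from Definition~\ref{Deq}. Factor the quadratic term of the equation as a product $u_iv_i$ of linear forms. Then
\begin{equation}\label{Esigma}
du_i\wedge dv_i=\sigma_i\,dx_i\wedge dy_i,\qquad\sigma_i^2=b_i^2-4a_ic_i,\qquad h(f)=2\sum_i\nu(\sigma_i).
\end{equation}
Let $\mf m_i$ be the maximal ideal of $C$ at $z_i$, and put $\Psi_i=\det(\mf m_i/\mf m_i^2)$. This line is generated by $du_i\wedge dv_i$. For $n=1,2$ there are exact sequences of sheaves on $C$
\begin{equation}\label{Eseq}
0\to\omega_X^n\to\omega_C^n\to\bigoplus_i\omega_C^n/\mf m_i^n\omega_C^n\to0.
\end{equation}
We trivialize $\omega_C/\mf m_i\omega_C$ by the residue along one of the two branches. Up to sign, \eqref{Eseq} then gives identifications
\begin{equation}\label{Eident}
\lambda_1(C)=\lambda_1(X),\qquad\lambda_2(C)=\lambda_2(X)\otimes\bigotimes_i\Psi_i.
\end{equation}

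The next lemma is the known compatibility of Mumford's isomorphism with gluing (compare \cite{Knu,Fre}). We include the argument because we need the exact constant.

\begin{lemma}\label{Lglue}
Suppose $r\geq1$. Let $G$ be a section of $D$ over $K'$ that vanishes at no node, and let $\mc Z$ be the curve $f+tG=0$ over $K'[[t]]$. Then $t^{-r}\mu_{\mc Z}$ is regular at $t=0$, with value
\[
\pm\prod_iG(z_i)\cdot\mu_X\otimes\bigotimes_i(du_i\wedge dv_i)^{-1}.
\]
Here $G(z_i)$ is computed in the chart used to define $u_i$ and $v_i$.
\end{lemma}

\begin{proof}
Consider the moduli stacks $\ol{\mc M}_{g+r}$ and $\ol{\mc M}_{g,2r}$ over $\Z$. On each of them, let $\lambda_n$ and $\mu$ refer to the underlying unpointed curve. The divisor of $\mu$ is the reduced boundary, by Theorem~\ref{Tsaito} applied to a regular model with one node.

Locally on $\ol{\mc M}_{g+r}$, each node has an equation $U_jV_j=\gamma_j$, and the boundary is defined by the product of the $\gamma_j$. The gluing map $\ol{\mc M}_{g,2r}\to\ol{\mc M}_{g+r}$ is \'etale locally the inclusion of $\gamma_1=\dots=\gamma_r=0$. The rule $d\gamma_i\mapsto dU_i\wedge dV_i$ identifies the conormal line of $\gamma_i=0$ with $\Psi_i$, independently of choices \cite{Knu}. Since \eqref{Eident} holds in families, the restriction of
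\[
\frac{\mu}{\gamma_1\cdots\gamma_r}\otimes\bigotimes_{i=1}^r dU_i\wedge dV_i
\]
is a global section of $\lambda_1^{13}\otimes\lambda_2^{-1}$ on $\ol{\mc M}_{g,2r}$. Its divisor is the reduced boundary, so it differs from $\mu$ by a global unit. The stack is smooth and proper over $\Z$ with geometrically connected fibers, so this unit is $\pm1$.

For the family $\mc Z$, we may choose $U_i,V_i$ to have linear parts $u_i,v_i$ at $t=0$. Then $\gamma_i=-G(z_i)t+O(t^2)$, and the lemma follows.
\end{proof}

Using \eqref{Eident}, define
\[
e_1=[\lambda_1(\mc W):\lambda_1(\mc X)],\qquad
e_2=\Bigl[\lambda_2(\mc W):\lambda_2(\mc X)\otimes\bigotimes_i du_i\wedge dv_i\Bigr].
\]

\begin{prop}\label{Pformula}
We have $\Delta(f)+\Art(X/K)=13e_1-e_2$.
\end{prop}

\begin{proof}
The element $\beta(f)$ generates $\lambda_1(\mc W)^{13}\otimes\lambda_2(\mc W)^{-1}$. Write
\[
\mu_X\otimes\bigotimes_i(du_i\wedge dv_i)^{-1}=c\,\beta(f),\qquad c\in K'.
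\]
Theorem~\ref{Tsaito}, applied to $\mc X$ over $\OK$, gives $\nu(c)=-\Art(X/K)+13e_1-e_2$. If $r=0$, then $c=\pm\disc_P(f)$ by Proposition~\ref{Puniv}. If $r\geq1$, then Proposition~\ref{Puniv} and Lemma~\ref{Lglue} show that the coefficient of $t^r$ in $\disc_P(f+tG)$ is $\pm c\prod_iG(z_i)$. Each linear form $G\mapsto G(z_i)$ is integral and has a unit coefficient, since $D$ is globally generated. Gauss's lemma now gives $\Delta(f)=\nu(c)$.
\end{proof}

\begin{remark}\label{Rreduction}
By Proposition~\ref{Pformula}, Theorem~\ref{Tmain} will follow once we know that $e_1\geq0$ and
\begin{equation}\label{Ekey}
e_2\leq12e_1+\tfrac32h(f).
\end{equation}
\end{remark}

\section{Proof of inequality \ref{Ekey}}\label{Sproof}

\subsection{Preliminary lemmas}
The main estimate is the following.

\begin{lemma}\label{Lsumset}
Suppose $\dim Q=2$. For every subset $U\subseteq Q\cap\Z^2$,
\[
|2Q|-|U+U|\leq6\,(|Q|-|U|).
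\]
\end{lemma}

\begin{proof}
Put $c=|Q|-|U|$. Pick's formula gives
\begin{equation}\label{Epick}
|2Q|=4|Q|-\per(Q)-3,
\end{equation}
which settles the case $U=\emptyset$. Otherwise let $Q'$ be the convex hull of $U$. We claim that
\begin{equation}\label{Etri}
|U+U|\geq4|U|-\per(Q')-3.
\end{equation}
If $\dim Q'\leq1$, this follows from $|U+U|\geq2|U|-1$ and $\per(Q')\geq2(|U|-1)$. If $\dim Q'=2$, we use a standard argument (compare \cite{MR}). Triangulate $Q'$ with vertex set $U$. By Euler's formula there are $3|U|-3-b$ edges, where $b\leq\per(Q')$ is the number of points of $U$ on the boundary. The vertices and the midpoints of the edges are distinct points of $\frac12(U+U)$, and \eqref{Etri} follows.

By \eqref{Epick} and \eqref{Etri}, it remains to prove that
\begin{equation}\label{Eper}
\per(Q')-\per(Q)\leq2c.
\end{equation}
We may assume $Q'\neq Q$. Work over $\CC$, and choose a smooth toric blowup $T'\to T$ on which $Q'$ defines a nef line bundle $L'$. Pull $D$, $L$ and $\omega_T$ back to $T'$. The divisor $L-L'$ is effective and nonzero, and $\omega_{T'}-\omega_T$ is effective. Since $L'$ and $D$ are nef,
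\[
\per(Q')=-\omega_{T'}\cdot L'\leq-\omega_T\cdot L'=(D-L)\cdot L'\leq D\cdot L-L\cdot L'.
\]
Also $\per(Q)=D\cdot L-L^2$. So the left side of \eqref{Eper} is at most $L^2-L\cdot L'$.

Let $\Gamma\subset T'$ be the zero locus of a general section of $L$. It is a smooth connected curve, whose genus $i$ is the number of interior lattice points of $Q$. Pick's formula gives
\[
L^2=|Q|+i-2\leq2|Q|-2.
\]
Since $L'-L$ has no sections, $H^0(T',L')$ injects into $H^0(\Gamma,L')$, and so $h^0(\Gamma,L')\geq|U|$. If $L'|_\Gamma$ is special, Clifford's theorem gives $L\cdot L'\geq2|U|-2$. If it is not, Riemann--Roch gives $L\cdot L'\geq|U|+i-1$. In both cases $L^2-L\cdot L'\leq2c$, which proves \eqref{Eper}.
\end{proof}

\begin{remark}
No such bound holds for arbitrary polygons. If $Q$ were the triangle with vertices $(0,0)$, $(n,0)$, $(0,1)$ and $U$ its bottom edge, then $U$ would omit one point and $U+U$ would omit $n+2$.
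\end{remark}

For a module $M$ of Laurent polynomials or differentials, let $M^2$ denote the span of the products of two of its elements.

\begin{lemma}\label{Lsquare}
Suppose $\dim Q=2$, and let $V_n=H^0(T_R,L^n)$. If $M\subseteq V_1$ is an $R$-lattice, then $M^2\subseteq V_2$ is an $R$-lattice, and $[V_2:M^2]\leq12\,[V_1:M]$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of $R$. For a submodule $N\subseteq V_n$ and $s\geq0$, let $N_s$ be the image of $V_n\cap\varpi^{-s}N$ in $V_n/\varpi V_n$. By the theory of elementary divisors,
\[
\length_R(V_n/N)=\sum_{s\geq0}\operatorname{codim}N_s.
\]
Let $U_s\subseteq Q\cap\Z^2$ be the set of lexicographic leading exponents of the nonzero elements of $M_s$, so that $|U_s|=\dim M_s$. Both $(M^2)_{2s}$ and $(M^2)_{2s+1}$ contain $(M_s)^2$, whose leading exponents include $U_s+U_s$. By Lemma~\ref{Lsumset}, each of the two has codimension at most $6\operatorname{codim}M_s$. Now sum over $s$.
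\end{proof}

When $Q$ is a segment we need a substitute for Lemma~\ref{Lsquare}.

\begin{lemma}\label{Lres}
Let $M$ be a sublattice of colength $\ell$ in the module of binary forms of degree $m\geq1$ over $\OK$. There are $F_1,F_2\in M$ with $\nu(\Res(F_1,F_2))\leq\frac{2m}{m+1}\ell$.
\end{lemma}

\begin{proof}
Choose a basis $G_0,\dots,G_m$ of the binary forms such that the $\pi^{w_j}G_j$ form a basis of $M$. Then $\sum w_j=\ell$. The polynomial $\Phi=\Res(\sum\alpha_jG_j,\sum\alpha'_jG_j)$ is homogeneous of degree $2m$, and its reduction is the Chow form of a rational normal curve over $k$.

An $s$-dimensional linear system on $\PP^1$ has degree at least $s$, so this curve is linearly semistable. Linearly semistable curves are Chow semistable \cite[Theorem~4.12]{Mum}. Give $\alpha_j$ and $\alpha'_j$ weight $w_j$. By the Hilbert--Mumford criterion, some monomial of weight at most $2m\ell/(m+1)$ has a unit coefficient in $\Phi$. So after replacing each $G_j$ by $\pi^{w_j}G_j$, some coefficient has valuation at most $2m\ell/(m+1)$. Since $k$ is infinite, the same bound holds for the value at suitable $\alpha_j,\alpha_j'\in\OK$.
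\end{proof}

We also recall a standard vanishing statement.

\begin{lemma}\label{Lvanish}
If $g\geq2$, then $H^1(\mc X,\omega^2)=0$.
\end{lemma}

\begin{proof}
Work over $\OK$. By Nakayama's lemma and duality, it suffices to show that $H^0(\mc X_k,\omega^{-1})=0$. Suppose that $s$ is a nonzero section. Write $\mc X_k=A+A'$, where $A\geq0$ is maximal among the subdivisors on which $s$ vanishes. Then $A'\neq0$, and $s$ defines a section of $\omega^{-1}(-A)|_{A'}$ that is nonzero on every reduced component of $A'$. Hence
\[
0\leq(-\omega-A)\cdot A'=-\omega\cdot A'+(A')^2.
\]
Both terms on the right are nonpositive, so both vanish. But $(A')^2=0$ forces $A'$ to be a positive rational multiple of $\mc X_k$, and then $\omega\cdot A'>0$.
\end{proof}

\subsection{Proof of Theorems \ref{Tmain} and \ref{Tdiff}}
By blowing up closed points of $\mc X$ over $\OK$, we obtain a regular model $\mc Y$ with a birational morphism $\phi\colon\mc Y\to\mc W$. These blowups do not change $R\Gamma(\omega)$ or $H^0(\omega^2)$. By duality, the trace identifies the torsion-free quotient of $H^1(\mc X,\omega)$ with $\OK$. Together with Lemma~\ref{Ltoric}, this gives
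\begin{equation}\label{Elambda}
\lambda_1(\mc X)=\pi^\tau\det H^0(\mc X,\omega),\qquad\lambda_1(\mc W)=\det V_1.
\end{equation}

\begin{prop}\label{Plattice}
There is an $R$-lattice $M\subseteq V_1=H^0(\mc W,\omega)$ with the following properties.
\begin{enumerate}
\item $[V_1:M]\leq e_1$. In particular $e_1\geq0$.
\item The residues of the elements of $M$ at the branches of the nodes lie in $R$.
\item Inside $H^0(C,\omega^2)$, we have $M^2\cap H^0(X,\omega^2)\subseteq H^0(\mc X,\omega^2)$.
\end{enumerate}
If $f$ is smooth, one can take $M=H^0(\mc X,\omega)$, and $e_1=e$.
\end{prop}

\begin{proof}
Let $S\subset\mc Y$ be the closure of the reduced preimage of the nodes. It is a Cartier divisor, finite and flat over $\OK$. Put
\[
N=H^0(\mc Y,\omega(S))\cap H^0(C,\omega).
\]
The trace map $\phi_*\omega_{\mc Y}\to\omega_{\mc W}$ shows that an element of $N$ is a regular section of $\omega_{\mc W}$ at the generic points of $\mc W_k$, since these lie outside $\phi(S)$. It is also regular on $C$. As $\mc W$ is Cohen--Macaulay, it is regular everywhere. Thus $N\subseteq H^0(\mc W,\omega)$.

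Now extend scalars to $R$, and let $M\subseteq N$ consist of the forms with residues in $R$. Then (2) holds. Consider the exact sequence
\[
0\to H^0(\mc Y,\omega)\to H^0(\mc Y,\omega(S))\xrightarrow{\ \mathrm{res}\ }\operatorname{Hom}_R(\mc O_S,R)\to H^1(\mc Y,\omega).
\]
Since $\mc O_S\subseteq R^{2r}$, the third module contains $R^{2r}$. It therefore contains the submodule $R^r$ of vectors with opposite entries at the two branches of each node. This submodule maps into the torsion of $H^1(\mc Y,\omega)$, because the entries of such a vector sum to zero. So $M/H^0(\mc X,\omega)$ is a sublattice of $R^r$ of index at most $\tau$. By \eqref{Elambda} we get $\det M\supseteq\lambda_1(\mc X)$, which is (1).

An element of $M^2$ is a section of $\omega_{\mc Y}^2(2S)$. If it has no pole on $X$, its restriction to $2S$ vanishes, because $2S$ is flat over $R$. It then lies in $H^0(\mc Y,\omega^2)=H^0(\mc X,\omega^2)$, which proves (3). The last assertion follows from the construction and \eqref{Elambda}.
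\end{proof}

\begin{prop}\label{Pdim2}
Inequality \eqref{Ekey} holds when $\dim Q=2$.
\end{prop}

\begin{proof}
In this case $g\geq2$. By Lemmas \ref{Ltoric} and \ref{Lvanish}, we have $\lambda_2=\det H^0(\omega^2)$ for both $\mc W$ and $\mc X$, and \eqref{Eseq} with $n=2$ is exact on global sections. Take $M$ as in Proposition~\ref{Plattice}, and let $M_2$ be the image of $M^2$ under the surjection $V_2\to H^0(\mc W,\omega^2)$. Lemma~\ref{Lsquare} gives
\begin{equation}\label{Eupper}
[\lambda_2(\mc W):\det M_2]\leq12e_1.
\end{equation}

We next bound the image of $M_2$ in $\omega_C^2/\mf m_i^2\omega_C^2$. Let $\eta_i$ be the Poincar\'e residue of $dx_i\wedge dy_i$ divided by the local equation of $\mc W$. It generates $\omega_{\mc W}$ along the closure of $z_i$. By \eqref{Esigma}, its residues on the two branches are $\pm\sigma_i^{-1}$. Hence, modulo $\mf m_i^2$, an element of $M$ lies in $(\sigma_iR+x_iR+y_iR)\eta_i$. An element of $M_2$ therefore lies, modulo $\mf m_i^2$, in the lattice
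\[
\Theta_i=(\sigma_i^2R+\sigma_ix_iR+\sigma_iy_iR)\,\eta_i^2.
\]
Put $\theta_i=\eta_i^2\wedge x_i\eta_i^2\wedge y_i\eta_i^2$, so that $\det\Theta_i=\sigma_i^4R\,\theta_i$. The identification \eqref{Eident} uses the form $\sigma_i\eta_i$, which has residues $\pm1$. Under it, $du_i\wedge dv_i$ corresponds to
\[
(\sigma_i\eta_i)^2\wedge u_i(\sigma_i\eta_i)^2\wedge v_i(\sigma_i\eta_i)^2=\sigma_i^7\theta_i.
\]
Combining this with Proposition~\ref{Plattice}(3), we obtain
\[
\det M_2\subseteq\lambda_2(\mc X)\otimes\bigotimes_i\det\Theta_i
=\lambda_2(\mc X)\otimes\bigotimes_i\sigma_i^{-3}\,du_i\wedge dv_i.
\]
So $[\lambda_2(\mc W):\det M_2]\geq e_2-3\sum_i\nu(\sigma_i)=e_2-\frac32h(f)$. Now compare with \eqref{Eupper}.
\end{proof}

For the rest of this subsection $f$ is a smooth equation. We pull $\omega_{\mc W}$ and $\omega_{\mc X}$ back to $\mc Y$, where both are nef, and define $Z$ and $\kappa$ as in \S\ref{Smain}.

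\begin{lemma}\label{Lkappa}
We have $\kappa\geq0$ and $e_2=e_1+\kappa$. If $\mc W$ is normal, then $e_1=\length R^1\phi_*\mc O_{\mc Y}$.
\end{lemma}

\begin{proof}
Write $Z=Z_+-Z_-$ with $Z_\pm$ effective and without common components. At the generic point of a component not contracted by $\phi$, the trace map gives $\omega_{\mc X}\subseteq\omega_{\mc Y}\subseteq\omega_{\mc W}$. So $Z_-$ is contracted by $\phi$, and
\[
Z_-^2=Z_+\cdot Z_-+\omega_{\mc X}\cdot Z_-\geq0.
\]
The intersection form is negative definite on the contracted curves. Thus $Z_-=0$, and so $\kappa\geq0$.

Define $e_n=[\lambda_n(\mc W):\lambda_n(\mc X)]$ for all $n\geq0$, and compare both lattices with $\Lambda_n=\det R\Gamma(\mc Y,\omega_{\mc W}^n)$. The cone of $\mc O_{\mc W}\to R\phi_*\mc O_{\mc Y}$ is supported on the curve $\mc W_k$. By the projection formula, $[\lambda_n(\mc W):\Lambda_n]$ is therefore a polynomial in $n$ of degree at most $1$. By Riemann--Roch on the divisor $nZ$,
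\[
[\Lambda_n:\lambda_n(\mc X)]=\chi(\omega_{\mc W}^n|_{nZ})=n^2\,\omega_{\mc W}\cdot Z-\tfrac12\,nZ\cdot(nZ+\omega_{\mc Y}).
\]
The coefficient of $n^2$ here is $\kappa/2$, so $e_2-2e_1+e_0=\kappa$. Duality identifies $\lambda_0$ with $\lambda_1$ on both models, compatibly on $X$. Hence $e_0=e_1$ and $e_2=e_1+\kappa$. Finally, if $\mc W$ is normal, the cone above is $R^1\phi_*\mc O_{\mc Y}[-1]$, and $e_0$ is the length of this sheaf.
\end{proof}

\begin{prop}\label{Pdim1}
If $\dim Q\leq1$, then $\kappa\leq\frac{4(g-1)}g\,\ell(f)$. In particular, \eqref{Ekey} holds.
\end{prop}

\begin{proof}
If $g=1$, the nef bundles $\omega_{\mc W}$ and $\omega_{\mc X}$ have degree $0$ on the special fiber, hence on each of its components. So $\kappa=0$.

Let $g\geq2$. Then $Q$ is a segment of lattice length $g-1$. There is a toric morphism $T\to\PP^1$ under which $\mc O(g-1)$ pulls back to $L$, and which identifies $V_1$ with the binary forms of degree $g-1$. The induced map $\mc Y\to\PP^1_{\OK}$ has degree $2$, since $\deg\omega_X=2g-2$. Choose $F_1,F_2\in H^0(\mc X,\omega)\subseteq V_1$ as in Lemma~\ref{Lres}.

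Let $A_j$ be the divisor on $\mc Y$ of $F_j$ as a section of $\omega_{\mc X}$. It is effective, and the divisor of $F_j$ as a section of $\omega_{\mc W}$ is $A_j+Z$. The two divisors $A_j$ are disjoint on the generic fiber, so their intersection number is defined. The divisors of $F_1$ and $F_2$ on $\PP^1_{\OK}$ have intersection number $\nu(\Res(F_1,F_2))$. By the projection formula,
\[
2\,\nu(\Res(F_1,F_2))=(A_1+Z)\cdot(A_2+Z)=A_1\cdot A_2+\kappa.
\]
The vertical part of $A_1$ meets $A_2$ nonnegatively because $\omega_{\mc X}$ is nef. The horizontal part does so because it shares no component with $A_2$. Therefore $\kappa\leq2\,\nu(\Res(F_1,F_2))\leq\frac{4(g-1)}g\ell(f)$.

Since $\ell(f)\leq e_1$, Lemma~\ref{Lkappa} now gives $e_2\leq5e_1$ for every $g\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Combine Remark~\ref{Rreduction} with Propositions \ref{Plattice}(1), \ref{Pdim2} and \ref{Pdim1}.
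\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdiff}]
We have $e_1=e$ and $e_2=e+\kappa$ with $\kappa\geq0$. So Proposition~\ref{Pformula} gives the stated formula, and \eqref{Ekey} gives $\kappa\leq11e$. It follows that equality holds in \eqref{Esmooth} if and only if $e=0$.

Suppose $e=0$. Then $H^0(\mc Y,\omega)=H^0(\mc W,\omega)$. Since $\omega_{\mc W}$ is globally generated, the trace $\phi_*\omega_{\mc Y}\to\omega_{\mc W}$ is surjective. At a point of codimension $1$, its image is $\omega_{\mc W}$ times the conductor of the normalization. Hence $\mc W$ is regular in codimension $1$, and so it is normal.

For normal $\mc W$, Lemma~\ref{Lkappa} shows that $e=0$ if and only if the singularities are rational. As $\mc W$ is Gorenstein, this means that they are rational double points.
\end{proof}

\subsection{Proof of Corollaries \ref{Chyp} and \ref{Csuper}}
Let $P$ be the triangle with vertices $(0,0)$, $(d,0)$, $(0,n)$, where $n\mid d$. If $f$ is monic of degree $n$ in $y$, then $\mc W_f$ is the curve $f=0$ in the total space of $\mc O(d/n)$ over $\PP^1_{\OK}$. It remains to identify $\disc_P$ on the two families in question.

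\begin{proof}[Proof of Corollary~\ref{Csuper}]
By Theorem~\ref{Tmain}, it suffices to prove the identity
\begin{equation}\label{Esuper}
\disc_P(y^n-F(x,1))=\pm\,n^{n(d-2)}\disc(F)^{n-1}
\end{equation}
of integer polynomials in the coefficients of $F$. The curve is smooth wherever $n\disc(F)$ is invertible, and $\disc(F)$ is irreducible. So the left side equals $c\disc(F)^m$, where every prime factor of the integer $c$ divides $n$.

To find $m$, take $F$ over $\CC[[t]]$ whose discriminant has a simple zero. The curve has one point that is not smooth, with local equation $y^n=x^2-t$ after a change of coordinates. Then \eqref{Elength} gives $m=n-1$.

To find $c$, let $p\mid n$ and take the equation of Example~\ref{Ewild}, for which $\disc(F)$ is a unit. Its singular scheme is cut out by $y^n-1-p$, $x^{d-2}$ and $n$. This has length $n(d-2)\nu(n)$, so $\nu(c)=n(d-2)\nu(n)$ by \eqref{Elength}.
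\end{proof}

\begin{proof}[Proof of Corollary~\ref{Chyp}]
Take $n=2$ and $d=2g+2$, so that $\dim Q\leq1$. The discriminant of the Weierstrass equation is $\disc(f)=2^{-4(g+1)}\disc(a^2+4b)$, where $a^2+4b$ is regarded as a form of degree $d$ \cite{Liu96}. Over $\Q$, this polynomial in the coefficients of $a$ and $b$ is irreducible, and the curve is smooth where it does not vanish. So $\disc_P(f)$ is a constant times a power of it. Setting $a=0$ and using \eqref{Esuper}, we find $\disc_P(f)=\pm\disc(f)$. Theorem~\ref{Tdiff} and Proposition~\ref{Pdim1} now give
\[
\nu(\disc(f))+\Art(X/K)=12e-\kappa\geq12\,\ell(f)-\frac{4(g-1)}g\,\ell(f)=\frac{8g+4}g\,\ell(f).\qedhere
\]
\end{proof}

\end{document}
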